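# The exact limits of non-adaptive cartoon approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, including the power of the logarithm, the best $N$-term approximation rate that a fixed orthonormal basis can achieve for planar $C^\beta$ cartoon images, for every $\beta>1$. The squared error is of order $N^{-\beta}(\log N)^{(1+\beta)/2}$ for $1<\beta<2$, of order $N^{-2}\log N$ for $\beta=2$, and of order $N^{-2}$ for $\beta>2$. No frame has faster coefficient decay. Moreover, no thresholding scheme in any frame breaks the $N^{-2}$ barrier, even for indicator functions of discs. We also find the exact coefficient decay for curvelets, which lowers the Candès–Donoho factor $(\log N)^3$ to $(\log N)^2$.

## 1. Introduction

### Setting

For $\beta=m+\vartheta$ with $m\in\mathbb N_0$ and $0<\vartheta\le1$, the space $C^\beta$ consists of the functions whose derivatives up to order $m$ are bounded and whose $m$-th derivatives are $\vartheta$-Hölder. The *cartoon class* $\mathcal E^\beta$ consists of the functions $f=g_0+g_1\mathbf 1_B$ on $\mathbb R^2$ such that:

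- $g_0,g_1$ are supported in the unit disc and have $C^\beta$ norm at most $1$;
- in each disc of radius $1/\nu$ centred in the unit disc, $B$ coincides with a rotation of a set $\{(x,y):x>E(y)\}$ with $\|E\|_{C^\beta}\le\nu$.

Here $\nu$ is any fixed, sufficiently large constant.

Let $\Phi=(\phi_\mu)$ be a frame of $L^2(\mathbb R^2)$, and let $c_n^*(f)$ be the $n$-th largest of the numbers $|\langle f,\phi_\mu\rangle|$. Put
$$\tau_N(f)=\sum_{n>N}c_n^*(f)^2,\qquad \tau_N(\mathcal E^\beta)=\sup_{f\in\mathcal E^\beta}\tau_N(f).$$
If $f_N$ is reconstructed from the $N$ largest coefficients with a dual frame, then $\|f-f_N\|_2^2\lesssim\tau_N(f)$. For an orthonormal basis, $\tau_N(f)$ equals the squared error of best $N$-term approximation. For a Riesz basis it is comparable to that error in the dual basis. Throughout, $N\ge2$.

### Previous results

Donoho's hypercube method [2] gives the benchmark $N^{-\beta}$ for $\mathcal E^\beta$; see also [3]. Kashin [8] proved the lower bound $N^{-2}$ for arbitrary orthogonal systems on the class of all convex sets. Adaptive schemes such as bandelets reach the exponent $\beta$ [10].

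For fixed frames, Candès and Donoho [1] proved $\tau_N(\mathcal E^2)\lesssim N^{-2}(\log N)^3$ for curvelets. The same bound holds for shearlets [5, 9], and recent work still quotes the rate only up to logarithms [11]. Grohs, Keiper, Kutyniok and Schäfer [3] proved $\tau_N(\mathcal E^\beta)\lesssim N^{-\beta}(\log N)^{1+\beta}$ for $\alpha$-curvelets with $\alpha=1/\beta$ and $1<\beta\le2$. All these frames are redundant.

Schäfer [13] showed that $\alpha$-curvelets and related $\alpha$-scaled systems cannot beat $N^{-2}$, however smooth the cartoon. He wrote that "no frame construction is known where a nonadaptive approximation scheme can break this $N^{-2}$ barrier and the quest for such frames remains open."

This leaves three questions. Can any frame break the barrier? Are the logarithms necessary? Is redundancy necessary? We answer all three.

### New results

Let $(\phi_\mu)$ and $(\tilde\phi_\mu)$ be any two Bessel sequences in $L^2(\mathbb R^d)$, for instance a frame and one of its duals. Define
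$$e_N(f)=\inf\Big\{\big\|f-\sum_{\mu\in I}t_\mu\langle f,\phi_\mu\rangle\tilde\phi_\mu\big\|_2^2:\ |I|\le N,\ |t_\mu|\le1\Big\}.$$
This bounds from below the error of every selection or shrinkage rule, even one that knows $f$.

**Theorem A (the barrier is universal).** *Let $d\ge2$. For any two Bessel sequences and almost every ball $D\subset\mathbb R^d$ (with respect to centre and radius),*
$$\limsup_{N\to\infty}N^{2/(d-1)}e_N(\mathbf 1_D)>0 .$$

For $d=3$ this shows that the shearlet exponent of [6] cannot be improved even for balls. Some restriction on the coefficients is necessary. Indeed, adjoin to an orthonormal basis small multiples of the indicators of a dense sequence of balls. The result is a frame in which one term with a free coefficient approximates any ball arbitrarily well.

Now return to the plane, and set
$$b=\min(\beta,2),\qquad \gamma=\begin{cases}1+\beta,&1<\beta<2,\\ 2,&\beta=2,\\ 0,&\beta>2,\end{cases}\qquad r_\beta(N)=N^{-b}(\log N)^{\gamma/2}.$$

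**Theorem B (the optimal rate).** *Let $\beta>1$.*

1. *There is an orthonormal basis of $L^2(\mathbb R^2)$ with $\tau_N(\mathcal E^\beta)\lesssim r_\beta(N)$.*
2. *Every frame of $L^2(\mathbb R^2)$ satisfies $\limsup_{N}\tau_N(\mathcal E^\beta)/r_\beta(N)>0$.*

Thus no frame has $\tau_N(\mathcal E^\beta)\lesssim N^{-\beta}$, for any $\beta>1$.

**Theorem C (the exact rate of curvelets).** *For the curvelets of [1] and the band-limited shearlets of [7],*
$$\tau_N(\mathcal E^2)\asymp N^{-2}(\log N)^2,\qquad \tau_N(\mathcal E^\beta)\lesssim N^{-2}\quad(\beta>2).$$
*For the $\alpha$-curvelets of [3] with $\alpha=1/\beta$ and $1<\beta<2$, we have $\tau_N(\mathcal E^\beta)\asymp N^{-\beta}(\log N)^{1+\beta}$.*

So parabolic scaling is not quite optimal for $C^2$ edges. The optimal rate is attained by the law
$$\text{width}\approx\text{length}^2\cdot\log(1/\text{length}).$$

Two remarks on scope. For redundant frames, the logarithmic lower bounds concern $\tau_N$, which is the quantity estimated in [1, 3, 5, 9], whereas Theorem A concerns the reconstruction error itself. The basis in Theorem B consists of sparse combinations of curvelet-like functions, and we do not claim that each element lives at a single scale and position.

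We write $\hat h(\xi)=\int h(\mathbf x)e^{-i\mathbf x\cdot\xi}d\mathbf x$. Auxiliary notation in Sections 2 and 3 is local to those sections.

## 2. Proof of Theorem A

Integration over spheres is essentially a wave propagator. Strichartz's inequality therefore limits how strongly a fixed function can correlate with a random ball.

Let $(z,r)$ be uniformly distributed in a compact box $\Omega\subset\mathbb R^d\times(0,\infty)$, and let $D=B(z,r)$. It suffices to prove the claim almost surely for each such box. Put
$$q=\frac{2(d+1)}{d-1},\qquad \kappa=1-\frac2q=\frac2{d+1}.$$
Let $\Pi_\lambda$ be the Fourier projection onto $\lambda\le|\xi|\le2\lambda$.

**Lemma 1.** *For $h\in L^2(\mathbb R^d)$,*
$$\|\langle\mathbf 1_D,h\rangle\|_{L^2(\Omega)}\lesssim\|h\|_{H^{-(d+1)/2}},\qquad \|\langle\mathbf 1_D,h\rangle\|_{L^q(\Omega)}\lesssim\|h\|_{H^{-d/2}}.\tag{1}$$
*Moreover, $\|\Pi_\lambda\mathbf 1_D\|_2^2\asymp\lambda^{-1}$ uniformly on $\Omega$ for large $\lambda$.*

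*Proof.* The asymptotics of the Bessel function $J_{d/2}$ give, for $|\xi|\ge1$,
$$\hat{\mathbf 1}_{B(0,r)}(\xi)=c_d\,r^{\frac{d-1}2}|\xi|^{-\frac{d+1}2}\cos\big(r|\xi|-\tfrac{(d+1)\pi}4\big)+O\big(|\xi|^{-\frac{d+3}2}\big).$$
The first and last assertions follow from Plancherel's theorem.

For the second, regard $\langle h,\mathbf 1_D\rangle$ as this Fourier multiplier applied to $h$ and evaluated at $z$. The main term is bounded by Strichartz's inequality [14], with $r$ as time:
$$\|e^{\pm ir\sqrt{-\Delta}}u\|_{L^q(\mathbb R^{d+1})}\lesssim\|u\|_{\dot H^{1/2}(\mathbb R^d)}.$$
The remainder and the frequencies $|\xi|\le1$ are bounded for each fixed $r$ by the embedding $H^1(\mathbb R^d)\subset L^q(\mathbb R^d)$. ∎

**Step 1: few $\phi_\mu$ have much low-frequency content.** Fix a real $\zeta\in C_c^\infty$ equal to $1$ on all the balls. Put $w_\mu=\|\zeta\phi_\mu\|_{H^{-d/2}}$. The Bessel property gives $\|\phi_\mu\|_2\lesssim1$ and $\sum_\mu|\widehat{\zeta\phi_\mu}(\xi)|^2\lesssim1$ for all $\xi$. Splitting the frequency integral at $|\xi|=|I|^{1/d}$, we get
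$$\sum_{\mu\in I}w_\mu^2\lesssim\log(2+|I|)$$
for every finite set $I$.

Let $(w_n^*)$ be the decreasing rearrangement, and set
$$u_m=2^m(w^*_{2^m})^2,\qquad U_m=\sum_{l\ge0}2^{-\kappa l}u_{m+l}.$$
Then $\sum_{m\le M}u_m\lesssim M$, and hence $\sum_{m\le M}U_m\lesssim M$. So $U_m\le C$ for infinitely many $m$. Since $2/q\le1$,
$$\Big(\sum_{n>2^m}(w_n^*)^q\Big)^{2/q}\le\sum_{k\ge m}2^{-\kappa k}u_k=2^{-\kappa m}U_m .$$
Thus for infinitely many $n$ there is a set $S$ of at most $n$ indices with $\|w\|_{\ell^q(S^c)}\lesssim n^{-\kappa/2}$. By (1), the coefficients $c_\mu=\langle\mathbf 1_D,\phi_\mu\rangle$ then satisfy
$$\Big(\mathbb E\sum_{\mu\notin S}|c_\mu|^q\Big)^{1/q}\lesssim n^{-\kappa/2}.\tag{2}$$

**Step 2: a test function that ignores $S$.** Fix a small $\delta>0$. For a large $n$ as above, define $\lambda$ by $n=\delta\lambda^d$. Let $V=\operatorname{span}\{\Pi_\lambda\tilde\phi_\mu:\mu\in S\}$, with orthogonal projection $P_V$. Then $\Pi=\Pi_\lambda-P_V$ is an orthogonal projection, and $\Pi\tilde\phi_\mu=0$ for $\mu\in S$.

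Applying (1) to an orthonormal basis of $V$ gives $\mathbb E\|P_V\mathbf 1_D\|_2^2\lesssim n\lambda^{-d-1}=\delta/\lambda$. So with probability at least $1-C\delta$,
$$\|\Pi\mathbf 1_D\|_2^2\asymp\lambda^{-1}.\tag{3}$$

Put $v_\mu=\|\zeta\Pi\tilde\phi_\mu\|_{H^{-d/2}}$. Multiplication by $\zeta$ is bounded on $H^{-d/2}$, so $v_\mu\lesssim\lambda^{-d/2}$. The Bessel property gives
$$\sum_\mu v_\mu^2\lesssim\int(1+|\xi|)^{-d}\,\|\Pi_\lambda(\zeta e^{i\xi\cdot\mathbf x})\|_2^2\,d\xi\lesssim\int_{\lambda\le|\eta|\le2\lambda}\int\frac{|\hat\zeta(\eta-\xi)|^2}{(1+|\xi|)^{d}}\,d\xi\,d\eta\lesssim1 .$$
Hence $\|v\|_{\ell^q}\lesssim\lambda^{-d\kappa/2}\le n^{-\kappa/2}$. By (1), the numbers $d_\mu=\langle\Pi\mathbf 1_D,\tilde\phi_\mu\rangle$ also satisfy (2).

**Step 3: conclusion.** By Markov's inequality, with probability at least $1-C\delta$ we have both (3) and
$$\|c\|_{\ell^q(S^c)}\|d\|_{\ell^q(S^c)}\le C_\delta n^{-\kappa}.$$
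On this event, Hölder's inequality shows that every sum $F$ allowed in the definition of $e_N(\mathbf 1_D)$ satisfies
$$|\langle F,\Pi\mathbf 1_D\rangle|\le\sum_{\mu\in I\setminus S}|c_\mu d_\mu|\le C_\delta(N/n)^\kappa .$$
Take $N=\lfloor c_\delta\lambda^{(d-1)/2}\rfloor$ with $c_\delta>0$ small. The right side is then at most $\frac12\|\Pi\mathbf 1_D\|_2^2$. Therefore $\|\mathbf 1_D-F\|_2\ge\frac12\|\Pi\mathbf 1_D\|_2$, and
$$e_N(\mathbf 1_D)\gtrsim\lambda^{-1}\gtrsim_\delta N^{-2/(d-1)}.$$
By Fatou's lemma, with probability at least $1-C\delta$ this event occurs for infinitely many $n$. Let $\delta\to0$. ∎

## 3. Straight edges against rough edges

The logarithms come from an uncertainty principle: the sparser a frame makes straight edges, the less sparse it makes rough ones. Fix a real, nonzero $w\in C_c^\infty$, supported in the unit disc, with $\|w\|_{C^\beta}\le1$.

**Proposition 2.** *Let $1<\beta\le2$ and $\sigma\ge0$. Suppose that a frame satisfies*
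$$\tau_N\big(w\mathbf 1_{\{x>u+vy\}}\big)\lesssim N^{-\beta}(\log N)^\sigma\qquad\text{uniformly in }u\in\mathbb R,\ |v|\le1.\tag{4}$$
*Then $\tau_N(\mathcal E^\beta)\gtrsim N^{-\beta}(\log N)^{\gamma-\sigma}$.*

*Proof.* **Step 1: a random edge.** Fix $Q$ with $Q^{\beta-1}>3^{2\beta}$. Let $J$ be a large integer; all constants will be independent of $J$. Put $W=Q^J$. Let $a=1$ if $\beta<2$ and $a=J^{-1/2}$ if $\beta=2$, so that $a^2J^{1+\beta}=J^\gamma$. For $1\le k\le J$ set
$$\omega_k=3^kW,\qquad \lambda_k=2\cdot3^{2\beta k}W,\qquad A_k=a\,\omega_k^{-\beta}.$$
The numbers
$$\delta=A_k\lambda_k^{1/2},\qquad\eta=\omega_k^{-1}(\lambda_kJ^\sigma)^{1/(2\beta)}$$
do not depend on $k$, and $\delta^2=a^2J^{-\sigma}\eta^{2\beta}$.

Let $\theta$ be uniformly distributed on $\mathbb T^J=(\mathbb R/2\pi\mathbb Z)^J$. Write $\theta^k$ for $\theta$ with $\pi$ added to the $k$-th coordinate, and $\omega=(\omega_1,\dots,\omega_J)$. We construct smooth real functions $E_\theta$ such that
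$$\begin{gathered}\|E_\theta\|_{C^\beta}\lesssim1,\qquad\|E_\theta\|_\infty\lesssim W^{-\beta},\qquad\|E_\theta-E_{\theta^k}\|_\infty\lesssim A_k,\\ E_\theta(y)=E_{\theta+y\omega}(0),\qquad\mathbb E\big[E_\theta(0)e^{i\theta_k}\big]=A_k/2.\end{gathered}\tag{5}$$

For $\beta<2$, take $E_\theta(y)=\sum_kA_k\cos(\omega_ky+\theta_k)$. The Hölder bound follows from $\sum_k\omega_k^{1-\beta}\min(1,\omega_k|h|)\lesssim|h|^{\beta-1}$, and the other properties are immediate.

For $\beta=2$, use the classical complex Riesz product (see [15])
$$R_\theta(y)=\operatorname{Im}\prod_{k=1}^J\big(1+ia\cos(\omega_ky+\theta_k)\big).$$
Since $(1+a^2)^{J/2}\le2$, we have $|R_\theta|\le2$ and $|R_\theta-R_{\theta^k}|\le4a$. The function $R_\theta$ is a combination of the characters $e^{i\epsilon\cdot(y\omega+\theta)}$ with $0\neq\epsilon\in\{0,\pm1\}^J$. Moreover $|\epsilon\cdot\omega|\ge\omega_k/2$ whenever $\epsilon_k\ne0$.

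Define $E_\theta$ by dividing each term by $(\epsilon\cdot\omega)^2$, so that $E_\theta''=-R_\theta$. Bohr's inequality states that $\|h\|_\infty\lesssim T^{-1}\|h'\|_\infty$ for a trigonometric sum with no frequency in $(-T,T)$. Applying it twice gives the first line of (5). The second line follows from the expansion.

**Step 2: the effect of changing one phase.** Let $\Omega=[-2,2]\times[-\frac12,\frac12]\times\mathbb T^J$, with Lebesgue measure in $(u,v)$ and probability measure in $\theta$. For $(u,v,\theta)\in\Omega$ the function $w\mathbf 1_{\{x>u+vy+E_\theta(y)\}}$ belongs to $\mathcal E^\beta$. Put $h_\mu=w\overline{\phi_\mu}$ and
$$X_\mu(u,v,\theta)=\int_{x>u+vy+E_\theta(y)}h_\mu,\qquad G_{\mu k}(u,v,\theta)=X_\mu(u,v,\theta)-X_\mu(u,v,\theta^k).$$
Thus $X_\mu$ is the $\mu$-th frame coefficient of this cartoon. As a function of $u\in\mathbb R$, $G_{\mu k}$ vanishes for $|u|>2$. Its Fourier transform in $u$ is
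$$\hat G_{\mu k}(\xi,v,\theta)=\iint h_\mu(x,y)\,e^{-i\xi(x-vy)}K_\xi(y,\theta)\,dx\,dy,\qquad K_\xi(y,\theta)=\int_{E_\theta(y)}^{E_{\theta^k}(y)}e^{i\xi t}dt.\tag{6}$$

By (5), $|K_\xi|\lesssim A_k$. The upper frame bound therefore gives $\sum_\mu|\hat G_{\mu k}|^2\lesssim A_k^2$ pointwise. For a single $\mu$, Plancherel's theorem in $v$ and then in $\xi$ gives
$$\int_{|\xi|>T}\int|\hat G_{\mu k}|^2\,dv\,d\xi\lesssim A_k^2/T.$$
For a finite index set $S$, split at $T=|S|^{1/2}$ to obtain
$$\sum_{\mu\in S}\|G_{\mu k}\|_{L^2(\Omega)}^2\lesssim A_k^2|S|^{1/2}.\tag{7}$$

Let $m_k(\xi)=\mathbb E[K_\xi(0,\theta)e^{i\theta_k}]$. Since $K_\xi(y,\theta)=K_\xi(0,\theta+y\omega)$, formula (6) yields
$$\mathbb E\big[\hat G_{\mu k}(\xi,v,\theta)e^{i\theta_k}\big]=m_k(\xi)\,\hat h_\mu(\xi,\omega_k-v\xi).\tag{8}$$
By (5), $m_k(\xi)=-A_k\big(1+O(|\xi|W^{-\beta})\big)$. Our choice of $Q$ gives $\lambda_JW^{-\beta}\to0$. Hence $|m_k|\ge A_k/2$ on $[\lambda_k,2\lambda_k]$ for large $J$.

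**Step 3: test functions.** Define
$$z_{\mu k}(u,v,\theta)=e^{i\theta_k}\lambda_k^{-1/2}\int_{\lambda_k}^{2\lambda_k}\frac{A_k}{m_k(\xi)}\,\overline{\hat h_\mu(\xi,\omega_k-v\xi)}\,e^{-i\xi u}\,d\xi,$$
$$p_{\mu k}=\lambda_k^{-1}\int_{-1/2}^{1/2}\int_{\lambda_k}^{2\lambda_k}|\hat h_\mu(\xi,\omega_k-v\xi)|^2\,d\xi\,dv .$$
The frame inequalities applied to modulations of $w$ give the first estimate below. The substitution $v\mapsto\omega_k-v\xi$ gives the second:
$$\sum_\mu p_{\mu k}\asymp1,\qquad p_{\mu k}\lesssim\lambda_k^{-2}.\tag{9}$$
The function $z_{\mu k}$ changes sign under $\theta\mapsto\theta^k$. So (8) and Plancherel's theorem give
$$\int_\Omega X_\mu z_{\mu k}=\frac12\int_\Omega G_{\mu k}z_{\mu k}=\frac\delta2\,p_{\mu k},\qquad\|z_{\mu k}\|_{L^2(\Omega)}^2\lesssim p_{\mu k}.\tag{10}$$
For fixed $\mu$, the functions $z_{\mu k}$ are mutually orthogonal because of the factors $e^{i\theta_k}$.

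Hypothesis (4) enters only through the following bound on $s_{\mu k}=\|z_{\mu k}\|_{L^\infty(\Omega)}/\eta$:
$$\sum_\mu s_{\mu k}\lesssim\lambda_k^2.\tag{11}$$
To prove it, write $\lambda=\lambda_k$. For $|v'|\le1$, let $Y_\mu(u,v')$ be the frame coefficients of $w\mathbf 1_{\{u<x-v'y\le u+1/\lambda\}}$. Their $\ell^2$ norm is $O(\lambda^{-1/2})$. The strip is a difference of two half-planes, so by (4) the $n$-th largest coefficient is $O(n^{-(1+\beta)/2}(\log n)^{\sigma/2})$. Use the first bound for the $\lceil(\lambda J^\sigma)^{1/\beta}\rceil$ largest coefficients and the second for the rest. Since $\log\lambda\asymp J$, this gives
$$\sum_\mu|Y_\mu(u,v')|\lesssim\lambda^{-1/2}(\lambda J^\sigma)^{1/(2\beta)}=\lambda^{-1/2}\omega_k\eta.\tag{12}$$

The function $Y_\mu(\cdot,v')$ is supported in $[-3,3]$, and its Fourier transform is $\hat h_\mu(\xi,-v'\xi)\int_0^{1/\lambda}e^{i\xi t}dt$. Hence
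$$|\hat h_\mu(\xi,-v'\xi)|\le2\lambda\int_{-3}^3|Y_\mu(u,v')|\,du\qquad(\lambda\le\xi\le2\lambda).$$
In the definition of $z_{\mu k}$, substitute $v'=v-\omega_k/\xi\in[-1,1]$, for which $d\xi=\xi^2\omega_k^{-1}dv'$. We obtain
$$\|z_{\mu k}\|_\infty\lesssim\lambda^{5/2}\omega_k^{-1}\int_{-1}^1\int_{-3}^3|Y_\mu|\,du\,dv'.$$
Together with (12), this proves (11).

**Step 4: summing over the $J$ scales.** Call a pair $(\mu,k)$ *good* if $\sum_{l\le k}s_{\mu l}\le M$. Write $\sum'$ for sums restricted to good pairs. By (11), for each $k$ at most $C\lambda_k^2/M$ indices $\mu$ are not good. By (9), we can therefore fix the constant $M$ so large that $\sum'_\mu p_{\mu k}\gtrsim1$ for every $k$.

By definition, $\sum'_ks_{\mu k}\le M$ for every $\mu$. Also, (7) and (11) give
$$\sum_\mu{}'s_{\mu k}\|G_{\mu k}\|_2^2\le\int_0^M\sum_{\mu:\,s_{\mu k}>t}\|G_{\mu k}\|_2^2\,dt\lesssim A_k^2\int_0^M\frac{\lambda_k}{\sqrt t}\,dt\lesssim\delta^2.\tag{13}$$

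Put $\varepsilon=\delta\eta$. Write $X_\mu=X_\mu^\flat+X_\mu^\sharp$, where $X_\mu^\flat$ is the nearest point to $X_\mu$ in the disc $\{|z|\le\varepsilon\}\subset\mathbb C$. Let $t_\mu=\|X^\flat_\mu\|_{L^2(\Omega)}$ and $\mathcal T=\sum_\mu t_\mu^2$. By orthogonality, (9) and (10),
$$\Big|\sum_{\mu,k}{}'\int X^\flat_\mu z_{\mu k}\Big|\lesssim\sum_\mu t_\mu\Big(\sum_kp_{\mu k}\Big)^{1/2}\lesssim(\mathcal TJ)^{1/2}.$$

The part $X^\sharp_\mu$ is a $2$-Lipschitz function of $X_\mu$, and it vanishes outside a set of measure $t_\mu^2/\varepsilon^2$. Using the sign change of $z_{\mu k}$ again,
$$\Big|\int X_\mu^\sharp z_{\mu k}\Big|=\frac12\Big|\int\big(X^\sharp_\mu(u,v,\theta)-X^\sharp_\mu(u,v,\theta^k)\big)z_{\mu k}\Big|\lesssim\frac{t_\mu}{\varepsilon}\,\|G_{\mu k}\|_2\,\eta s_{\mu k}.$$
Cauchy–Schwarz, first in $k$ and then in $\mu$, together with (13), gives
$$\sum_{\mu,k}{}'\Big|\int X_\mu^\sharp z_{\mu k}\Big|\lesssim\delta^{-1}\sum_\mu t_\mu\Big(M\sum_k{}'s_{\mu k}\|G_{\mu k}\|_2^2\Big)^{1/2}\lesssim(\mathcal TJ)^{1/2}.$$
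On the other hand, $\sum'_{\mu,k}\int X_\mu z_{\mu k}\gtrsim J\delta$ by (10). Therefore $\mathcal T\gtrsim J\delta^2$.

For every $N$ we have $\mathcal T\le4\big(N\varepsilon^2+\tau_N(\mathcal E^\beta)\big)$. Choose $N_J=\lfloor cJ\eta^{-2}\rfloor$ with $c$ small. Then
$$\tau_{N_J}(\mathcal E^\beta)\gtrsim J\delta^2=a^2J^{1-\sigma}\eta^{2\beta}\asymp J^{\gamma-\sigma}N_J^{-\beta}.$$
Finally, $\log N_J\asymp J$ and $N_{J+1}\asymp N_J$. The monotonicity of $\tau_N$ gives the claim for all $N$. ∎

## 4. Sharp upper bounds for curvelet-type systems

Fix $b\in(1,2]$ and $\sigma\ge0$. Put $k_0=0$ and $k_j=\min\{j,\lceil(j+\sigma\log_2j)/b\rceil\}$ for $j\ge1$. Set
$$L_j=2^{-k_j},\qquad H_j=(2^j/L_j)^{1/2}.$$
For $j'\ge j\ge1$,
$$j/2\le k_j\le j,\qquad0\le k_{j'}-k_j\le j'-j+C,\qquad2^jL_j^b\asymp j^{-\sigma}.\tag{14}$$

The following is a band-limited variant of the molecules of [4], with width $2^{-j}$ and length $L_j$.

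**Definition.** A *$(b,\sigma)$-system* is a family
$$\psi_\mu(\mathbf x)=H_j\,u_\mu\big(M_{j\ell}(\mathbf x-\mathbf x_\mu)\big),\qquad M_{j\ell}\mathbf x=\big(2^j\,\mathbf x\cdot e_{j\ell},\ L_j^{-1}\,\mathbf x\cdot e_{j\ell}^\perp\big).$$
Each index $\mu$ has a scale $j\ge0$, a direction label $\ell$ with unit vector $e_{j\ell}$, and a position $\mathbf x_\mu$. We require:

- **(S1)** The $\hat u_\mu$ are supported in a fixed ball, and their derivatives of each order are uniformly bounded. If $j\ge1$, then $\hat\psi_\mu$ vanishes on $|\xi|<2^j/C$.
- **(S2)** Each arc of length $(2^jL_j)^{-1}$ contains $e_{j\ell}$ for at most $C$ labels $\ell$. For fixed $(j,\ell)$, each unit square contains $M_{j\ell}\mathbf x_\mu$ for at most $C$ indices $\mu$.

The $\alpha$-curvelets of [3] form a $(1/\alpha,0)$-system. The curvelets of [1] and the shearlets of [7] form $(2,0)$-systems once their scales are indexed by frequency $2^j$.

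We measure sparsity by
$$\mathcal N_\varepsilon(c)=\sum_\mu\min\big\{(|c_\mu|/\varepsilon)^{1/2},\ |c_\mu|/\varepsilon\big\}.$$
This functional is subadditive and dominates $\#\{\mu:|c_\mu|\ge\varepsilon\}$. For $0<\varepsilon\le\frac12$ put
$$\Lambda=\log(1/\varepsilon),\qquad p=\frac2{1+b}\in[\tfrac23,1).$$
A bound $\mathcal N_\varepsilon(c)\lesssim\varepsilon^{-p}\Lambda^{\kappa p/2}$ with $\kappa\ge0$ implies $c_n^*\lesssim n^{-1/p}(\log n)^{\kappa/2}$. It therefore implies $\tau_N\lesssim N^{-b}(\log N)^\kappa$.

**Proposition 3.** *Let $\beta>1$, $b=\min(\beta,2)$ and $0\le\sigma\le\gamma/2$. In any $(b,\sigma)$-system, the coefficients $c$ of $f\in\mathcal E^\beta$ satisfy*
$$\mathcal N_\varepsilon(c)\lesssim\varepsilon^{-p}\Lambda^{(\gamma-\sigma)p/2}.$$
*For the straight edges in (4), they satisfy $\mathcal N_\varepsilon(c)\lesssim\varepsilon^{-p}\Lambda^{\sigma p/2}$.*

Say that a sequence has *type $(n,a)$* if $\sum_\mu|c_\mu|^q\lesssim na^q$ for both $q=\frac12$ and $q=1$. It then behaves like $n$ entries of size $a$.

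**Lemma 4.** *Fix a scale $j$, write $L=L_j$, and let $\mu$ range over the indices of scale $j$.*

*(a) If $h$ is supported in a fixed ball and $|h|\lesssim2^{-jb}$, then $(\int h\psi_\mu)$ has type $(4^j,2^{-j(1+b)})$.*

*(b) Let $j\ge1$ and $2^{-j}\le s\le L$. Let $\Gamma,D$ be real functions with*
$$|\Gamma'|\lesssim1,\qquad|\Gamma^{(m)}|\lesssim2^{-j}s^{-m}\ \ (2\le m\le8),\qquad|D^{(m)}|\lesssim2^{-j}s^{-m}\ \ (0\le m\le8).$$
*Let $\rho$ be supported in a fixed interval, with $\sum_{m=0}^9s^m\|\rho^{(m)}\|_2\le A$. Then*
$$c_\mu=\sup_{0\le t\le1}\Big|\int\rho(y)\,\psi_\mu\big(\Gamma(y)+tD(y),y\big)\,dy\Big|$$
*has type $(L/s^2,\ AsH_j)$.*

*(c) If $s=2^{-j}$, the derivative hypotheses in (b) may be replaced by $|\Gamma'|\lesssim1$, $|D|\lesssim2^{-j}$ and $|\rho|\le A$.*

*Proof.* (a) For fixed $\ell$ we have $\|\psi_\mu\|_1\lesssim H_j^{-1}$ and $\sum_\mu|\psi_\mu|\lesssim H_j$. By Cauchy–Schwarz, these functions form a Bessel sequence with a uniform bound. The Fourier supports for different $\ell$ have bounded overlap, so the whole scale is uniformly Bessel. Thus $\|c\|_2\lesssim2^{-jb}$.

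For $T\ge1$ there are $O(T^24^j)$ indices with $|\mathbf x_\mu|\le T$. Hölder's inequality handles those with $|\mathbf x_\mu|\le C$. For the others, $|c_\mu|\lesssim_m2^j(2^{j/2}|\mathbf x_\mu|)^{-m}$ for every $m$, which is more than enough.

(b) Use a smooth partition of unity to split $\rho$ into $O(1/s)$ pieces $\rho_I$, supported in intervals $I=[y_0-s,y_0+s]$ of bounded overlap. Put $A_I=\max_{m\le8}s^m\|\rho_I^{(m)}\|_\infty$. Then
$$A_I\lesssim s^{-1}\sum_{m\le9}s^m\int_I|\rho^{(m)}|,$$
so $\sum_IA_I^q\lesssim A^q/s$ for $q=\frac12,1$. By the $q$-triangle inequality, it suffices to show that each piece gives a sequence of type $(L/s,\ A_IsH_j)$.

Substitute $y=y_0+sr$ with $|r|\le1$. The argument of $u_\mu$ becomes $Z_\mu+rV_\ell+R(r)$, where
$$Z_\mu=M_{j\ell}\big((\Gamma(y_0),y_0)-\mathbf x_\mu\big),\qquad V_\ell=sM_{j\ell}(\Gamma'(y_0),1).$$
Since $\|M_{j\ell}\|=2^j$, the remainder $R$ is bounded in $C^8$, uniformly in $t$. We claim that
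$$\Big|\int\rho_I(y_0+sr)\,u_\mu\big(Z_\mu+rV_\ell+R(r)\big)\,dr\Big|\lesssim A_I\,(1+|V_\ell|+|Z_\mu|)^{-8}.\tag{15}$$

If $|Z_\mu|\ge C(1+|V_\ell|)$, or if $|V_\ell|$ is bounded, this follows from the decay of $u_\mu$. Suppose instead that $|V_\ell|$ is large and $|Z_\mu|\lesssim|V_\ell|$. Since $|V_\ell|\lesssim2^jL$, the number $2^jL$ is large too. Then (S1) forces $|\zeta_1|\gtrsim1$ for $\zeta\in\operatorname{supp}\hat u_\mu$. The second component of $V_\ell$ is $O(s/L)=O(1)$, so $|\zeta\cdot V_\ell|\gtrsim|V_\ell|$ on this support. Insert the Fourier inversion formula for $u_\mu$, and integrate by parts eight times against $e^{ir\zeta\cdot V_\ell}$. This proves (15).

By (S2), the sum of $(1+|V_\ell|+|Z_\mu|)^{-8q}$ over the indices with label $\ell$ is $O((1+|V_\ell|)^{-2})$. For $T\ge1$, the condition $|V_\ell|\le T$ confines $e_{j\ell}$ to two arcs of length $O(T/(2^js))$. It therefore holds for $O(TL/s)$ labels. The sum over $\ell$ is thus $O(L/s)$, as required.

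(c) Split into $O(2^j)$ intervals of length $s$. On each, the argument of $u_\mu$ is $Z_\mu+O(1)$, so the integral is $O\big(AsH_j(1+|Z_\mu|)^{-8}\big)$. There are $O(2^jL)=O(L/s)$ labels, and the claim follows. ∎

*Proof of Proposition 3.* Rotation and complex conjugation preserve (S1) and (S2). By a partition of unity, it suffices to estimate $\int f\psi_\mu$ for $f=g\mathbf 1_{\{x>E(y)\}}$, where $g$ and $E$ have bounded supports and bounded $C^\beta$ norms. For straight edges, $E$ can be taken bounded in $C^3$. Scale $0$ is covered by Lemma 4(a). Fix $j\ge1$ and drop the subscript $\mu$.

**Step 1: reduction to the edge.** Let $\Psi=2^j\nabla\Delta^{-1}\psi$, so that $\psi=2^{-j}\operatorname{div}\Psi$. The symbol of this operator is a smooth function of $\xi/2^j$ on $\operatorname{supp}\hat\psi$, and $\|2^{-j}M_{j\ell}\|\le1$. Hence both components of $\Psi$ again satisfy (S1). Define
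$$\mathcal L(\rho,E)=-2^{-j}\int\rho(y)\,\big(\Psi_1-E'(y)\Psi_2\big)(E(y),y)\,dy .$$
The divergence theorem gives
$$\int_{x>E}g\psi=\mathcal L(\rho,E)-2^{-j}\int_{x>E}\nabla g\cdot\Psi,\qquad\rho(y)=g(E(y),y).\tag{16}$$

Let $\tilde g$ be a mollification of $g$ at scale $2^{-j}$. Then
$$|\nabla g-\nabla\tilde g|\lesssim2^{-j(b-1)},\qquad|\nabla\tilde g|\lesssim1,\qquad|\nabla^2\tilde g|\lesssim2^{j(2-b)}.$$
In the last integral of (16), write $\nabla g=\nabla(g-\tilde g)+\nabla\tilde g$, and apply (16) again to each pair $(\partial_m\tilde g,\Psi_m)$. This produces area integrals with densities $O(2^{-jb})$ and edge integrals with densities $O(2^{-2j})$. They are covered by Lemma 4(a), and by Lemma 4(c) with $A\lesssim2^{-jb}$.

**Step 2: decomposition of the edge.** Take a real $\varphi\in C_c^\infty(\mathbb R)$ with integral $1$ and vanishing first and second moments. Let $E_k$ and $\rho_k$ be the convolutions of $E$ and $\rho$ with $2^k\varphi(2^k\cdot)$. Put $D_k=E_{k+1}-E_k$ and $s=2^{-k}$. Taylor's formula and the Lipschitz continuity of $\rho$ give
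$$|E_k'|\lesssim1,\qquad|E_k^{(m)}|\lesssim s^{b-m}\ \ (m\ge2),\qquad|D_k^{(m)}|\lesssim s^{\min(\beta,3)-m}\ \ (m\ge0),$$
$$|\rho_k|\lesssim1,\qquad|\rho_k^{(m)}|\lesssim s^{1-m}\ \ (m\ge1),\qquad|(\rho_{k+1}-\rho_k)^{(m)}|\lesssim s^{1-m}\ \ (m\ge0).$$
For $k_j\le k\le j$ we have $s^b\lesssim2^{-j}$ by (14). So $E_k$, $E_{k+1}$ and $D_k$ satisfy the hypotheses of Lemma 4(b).

Put $\alpha_k=s^{-b}\sum_{m\le9}s^m\|D_k^{(m)}\|_2$. Then
$$\alpha_k\lesssim1\ \text{ always},\qquad\sum_k\alpha_k^2\lesssim1\ \text{ if }\beta=2,\qquad\alpha_k\lesssim2^{-ck}\ \text{ if }\beta>2\text{ or the edge is straight},\tag{17}$$
with $c>0$. The first and third bounds follow from the estimate for $D_k$. For the second, Plancherel's theorem gives
$$\alpha_k^2\lesssim\int|\widehat{E''}(\xi)|^2\min\big(|2^{-k}\xi|,|2^{-k}\xi|^{-1}\big)^2d\xi,$$
and $\|E''\|_2\lesssim1$.

Applying (16) to a function of $y$ alone, for two different edges, gives the identity
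$$\mathcal L(\rho_k,\Gamma+D)-\mathcal L(\rho_k,\Gamma)=-\int_0^1\!\!\int D(y)\,\big(\rho_k\psi+2^{-j}\rho_k'\Psi_2\big)\big(\Gamma(y)+tD(y),y\big)\,dy\,dt.\tag{18}$$
Now write $\mathcal L(\rho,E)$ as the telescoping sum of the following terms.

- $\mathcal L(\rho_{k_j},E_{k_j})$. Lemma 4(b) applies with $s=L_j$ and $A\lesssim2^{-j}$.
- $\mathcal L(\rho_{k+1}-\rho_k,E_{k+1})$ for $k_j\le k<j$. Lemma 4(b) applies with $A\lesssim2^{-j}s\le2^{k-j}s^b$.
- $\mathcal L(\rho_k,E_{k+1})-\mathcal L(\rho_k,E_k)$ for $k_j\le k<j$. By (18), Lemma 4(b) applies with $A\lesssim\alpha_ks^b$.
- $\mathcal L(\rho-\rho_j,E)$ and $\mathcal L(\rho_j,E)-\mathcal L(\rho_j,E_j)$. Using (18) for the latter, Lemma 4(c) applies with $A\lesssim2^{-jb}$.

Let $a_{jk}=2^{-k(1+b)}H_j$. We have shown that the coefficient sequence at scale $j$ is a sum of sequences of the types below. The last column uses (14) and $1-p/2=bp/2$.

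| | Range | $n$ | $a$ | Order of $na^p$ |
|---|---|---|---|---|
| I | | $4^j$ | $2^{-j(1+b)}$ | $1$ |
| II | | $1/L_j$ | $1/H_j$ | $j^{\sigma p/2}$ |
| III | $k_j\le k\le j$ | $4^kL_j$ | $2^{k-j}a_{jk}$ | $2^{-(j-k)p}j^{-\sigma p/2}$ |
| IV | $k_j\le k<j$ | $4^kL_j$ | $\alpha_ka_{jk}$ | $\alpha_k^p\,j^{-\sigma p/2}$ |

**Step 3: summation.** Every $a$ in the table is $O(2^{-j/2})$. So the coefficients at scale $j$ have $\ell^1$ norm $O(j^{1+\sigma}2^{-j(1-p)/2})$. The scales $j>C\Lambda$ therefore contribute $O(1)$ to $\mathcal N_\varepsilon$.

A sequence of type $(n,a)$ satisfies
$$\mathcal N_\varepsilon\lesssim\varepsilon^{-p}\,(na^p)\,\Theta(a/\varepsilon),\qquad\Theta(t)=\min(t^{1/2-p},t^{1-p}).$$
Since $\frac12<p<1$, the sum of $\Theta(a/\varepsilon)$ is $O(1)$ over any family of values $a$ with boundedly many members in each dyadic interval.

By (14), the values $a$ form such a family, as $j$ varies, in row I, in row II, in row III with $j-k$ fixed, and in row IV with $k$ fixed. Summing, and using $j\ge k$ in row IV, we get
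$$\varepsilon^p\mathcal N_\varepsilon(c)\lesssim\Lambda^{\sigma p/2}+\sum_{1\le k\le C\Lambda}k^{-\sigma p/2}\alpha_k^p .$$
It remains to bound the last sum using (17).

- If $\beta>2$ or the edge is straight, it is $O(1)$.
- If $\beta<2$, then $\gamma p/2=1$ and $\sigma p/2\le\frac12$. The sum is $O(\Lambda^{1-\sigma p/2})=O(\Lambda^{(\gamma-\sigma)p/2})$.
- If $\beta=2$, then $p=\frac23$ and $\sigma\le1$. By Hölder's inequality the sum is at most
$$\Big(\sum_{k\le C\Lambda}k^{-\sigma/2}\Big)^{2/3}\Big(\sum_k\alpha_k^2\Big)^{1/3}\lesssim\Lambda^{(2-\sigma)/3}=\Lambda^{(\gamma-\sigma)p/2}.$$

Since $\sigma\le\gamma-\sigma$, the proposition follows. ∎

## 5. Removing the redundancy

Call a bounded operator between $\ell^2$ spaces *sparse* if the columns of its matrix are uniformly bounded in $\ell^{1/2}$. Sums and products of sparse operators are sparse. If $B$ is sparse, subadditivity gives
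$$\mathcal N_\varepsilon(Bc)\lesssim\mathcal N_\varepsilon(c),\tag{19}$$
uniformly in $\varepsilon$.

**Lemma 5.** *For every $b\in(1,2]$ and $\sigma\ge0$ there is a $(b,\sigma)$-system that is a Parseval frame, has a sparse Gram matrix, and contains an infinite orthogonal subfamily with norms bounded below.*

*Proof.* We follow the construction of [1, 3], with a different number of directions. Choose smooth real functions $W,V$ supported in $[\frac12,2]$ and $[-1,1]$ respectively, and a smooth real radial $\chi_{00}$ supported in $|\xi|\le2$, such that
$$\chi_{00}(\xi)^2+\sum_{j\ge1}W(2^{-j}|\xi|)^2=1,\qquad\sum_{\ell\in\mathbb Z}V(t-\ell)^2=1.$$
Take $e_{00}=(1,0)$. For $j\ge1$, let $n_j=4\cdot2^jL_j$, which is an integer. For $0\le\ell<n_j$, let $e_{j\ell}$ have angle $\pi\ell/n_j$, and set
$$\chi_{j\ell}(\xi)=W(2^{-j}|\xi|)\sum_{r\in\mathbb Z}V\Big(\frac{n_j}{\pi}\arg\xi-\ell-rn_j\Big).$$
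Then $\sum_{j,\ell}\chi_{j\ell}^2=1$. The functions $\chi_{j\ell}\circ M_{j\ell}^{T}$ are supported in $[-\pi,\pi]^2$ and have uniformly bounded derivatives of each order. Define
$$\hat\psi_{j\ell m}(\xi)=H_j^{-1}\chi_{j\ell}(\xi)\,e^{-i\xi\cdot M_{j\ell}^{-1}m},\qquad m\in\mathbb Z^2.$$
This is a $(b,\sigma)$-system with $\|\psi_{j\ell m}\|_2\asymp1$. Expanding $\hat f\chi_{j\ell}$ in a Fourier series on $M_{j\ell}^T[-\pi,\pi]^2$ shows that it is a Parseval frame. The functions $\psi_{3n,0,0}$, $n\ge1$, have disjoint Fourier supports.

The support of each $\chi_{j\ell}$ meets those of boundedly many $\chi_{j'\ell'}$. For these, $M_{j'\ell'}M_{j\ell}^{-1}$ and its inverse are bounded, by (14). So $(\chi_{j\ell}\chi_{j'\ell'})\circ M_{j'\ell'}^T$ has uniformly bounded derivatives of each order, and
$$|\langle\psi_{j\ell m},\psi_{j'\ell'm'}\rangle|\lesssim\big(1+|m'-M_{j'\ell'}M_{j\ell}^{-1}m|\big)^{-6}.$$
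Hence the Gram matrix is sparse. ∎

The next lemma is a unitary version of Pełczyński's decomposition method [12].

**Lemma 6.** *Let $T:L^2\to\ell^2(\mathcal M)$ be the analysis operator of the frame in Lemma 5, where $\mathcal M$ is its index set. There is a unitary $U:L^2\to K=\ell^2(\mathcal M\times\mathbb N)$ such that $UT^*$ is sparse.*

*Proof.* The operator $T$ is an isometry. The projections $P=TT^*$ and $P^\perp=I-P$ are sparse.

Let $S:K\to L^2$ be an isometry sending the unit vectors to the normalised members of the orthogonal subfamily. The matrices of $TS$ and $S^*T^*$ are submatrices of $P$ up to bounded factors, so both are sparse.

Split the index set of $K$ into two infinite parts. This gives isometries $R_1,R_2:K\to K$ that send unit vectors to unit vectors and satisfy $R_1R_1^*+R_2R_2^*=I$. The map
$$Zf=\big(f-SS^*f+SR_1^*S^*f,\ \ R_2^*S^*f\big)$$
is unitary from $L^2$ onto $L^2\oplus K$. Indeed, it is the identity on $(\operatorname{ran}S)^\perp$, and it maps $\operatorname{ran}S$ unitarily onto $\operatorname{ran}S\oplus K$.

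Write the elements of $K$ as sequences $(x_1,x_2,\dots)$ in $\ell^2(\mathcal M)$. The map
$$Y\big(f,(x_1,x_2,\dots)\big)=\big(Tf+P^\perp x_1,\ Px_1+P^\perp x_2,\ Px_2+P^\perp x_3,\ \dots\big)$$
is unitary from $L^2\oplus K$ onto $K$, because $T$ maps $L^2$ unitarily onto $\operatorname{ran}P$.

Set $U=YZ$. Then $UT^*$ is a finite sum of finite products of the operators $P$, $TS$, $S^*T^*$, $R_1^*$, $R_2^*$, coordinate inclusions and shifts, and block-diagonal copies of $P$ and $P^\perp$. All of these are sparse. ∎

## 6. Proofs of Theorems B and C

**Theorem B(1).** Take the frame of Lemma 5 with $\sigma=\gamma/2$, and take $U$ from Lemma 6. The images under $U^*$ of the unit vectors of $K$ form an orthonormal basis of $L^2(\mathbb R^2)$. The coefficient sequence of $f$ in this basis is $Uf=(UT^*)Tf$. By (19) and Proposition 3,
$$\mathcal N_\varepsilon(Uf)\lesssim\varepsilon^{-p}\Lambda^{\gamma p/4}\qquad(f\in\mathcal E^\beta).$$
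Hence $\tau_N(\mathcal E^\beta)\lesssim N^{-b}(\log N)^{\gamma/2}$.

**Theorem B(2).** Let $\beta>2$. For an open set of discs $D$, a fixed positive multiple of $\mathbf 1_D$ belongs to $\mathcal E^\beta$. With the canonical dual frame, $e_N(\mathbf 1_D)\lesssim\tau_N(\mathbf 1_D)$. Theorem A gives the claim.

Let $1<\beta\le2$. If the upper limit is infinite, there is nothing to prove. Otherwise (4) holds with $\sigma=\gamma/2$, because the straight edges belong to $\mathcal E^\beta$. Proposition 2 then gives $\tau_N(\mathcal E^\beta)\gtrsim r_\beta(N)$ for all $N$.

**Theorem C.** These frames are $(b,0)$-systems. Proposition 3 gives $\tau_N(\mathcal E^\beta)\lesssim N^{-b}(\log N)^\gamma$. For $\beta\le2$ it also gives (4) with $\sigma=0$, and Proposition 2 supplies the matching lower bound. ∎

## References

1. E. J. Candès, D. L. Donoho, *New tight frames of curvelets and optimal representations of objects with piecewise $C^2$ singularities*, Comm. Pure Appl. Math. 57 (2004).
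2. D. L. Donoho, *Sparse components of images and optimal atomic decompositions*, Constr. Approx. 17 (2001).
3. P. Grohs, S. Keiper, G. Kutyniok, M. Schäfer, *Cartoon approximation with $\alpha$-curvelets*, arXiv:1404.1043.
4. P. Grohs, G. Kutyniok, *Parabolic molecules*, Found. Comput. Math. 14 (2014).
5. K. Guo, D. Labate, *Optimally sparse multidimensional representation using shearlets*, SIAM J. Math. Anal. 39 (2007).
6. K. Guo, D. Labate, *Optimally sparse representations of 3D data with $C^2$ surface singularities using Parseval frames of shearlets*, SIAM J. Math. Anal. 44 (2012).
7. K. Guo, D. Labate, *The construction of smooth Parseval frames of shearlets*, Math. Model. Nat. Phenom. 8 (2013).
8. B. S. Kashin, *Lower bounds for $n$-term approximations of plane convex sets and related topics*, Math. Notes 72 (2002).
9. G. Kutyniok, W.-Q Lim, *Compactly supported shearlets are optimally sparse*, J. Approx. Theory 163 (2011).
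10. E. Le Pennec, S. Mallat, *Bandelet image approximation and compression*, Multiscale Model. Simul. 4 (2005).
11. H. Matt, E. Riegler, F. Voigtlaender, *Maximally spread out measures and implications for phase transitions in approximation theory*, arXiv:2608.30549.
12. A. Pełczyński, *Projections in certain Banach spaces*, Studia Math. 19 (1960).
13. M. Schäfer, *The role of $\alpha$-scaling for cartoon approximation*, arXiv:1612.01036.
14. R. S. Strichartz, *Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations*, Duke Math. J. 44 (1977).
15. A. Zygmund, *Trigonometric Series*, 2nd ed., Cambridge University Press, 1959.
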